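# The worst-case degree of a Gröbner basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large can the degree of a Gröbner basis be, for an ideal generated in degree $d$ in $n$ variables? Since 1990–91 the known bounds have been roughly $d^{2^{n/2}}$ from below and $d^{2^n}$ from above. We close this gap. For fixed $n\ge3$, the worst case among homogeneous ideals is $(2+o(1))(d^2/2)^{2^{n-3}}$ as $d\to\infty$, and two products of linear forms attain it. The dimension-dependent bound of Mayr and Ritscher is likewise asymptotically exact. In contrast, we bound Castelnuovo–Mumford regularity by $(120d)^{F_{n-1}}$, where $F_n$ is the Fibonacci sequence.

## 1. Introduction

Let $k$ be an infinite field of any characteristic, and let $S=k[x_1,\dots,x_n]$. Let $D(n,d)$ be the least integer such that every ideal of $S$ generated in degrees $\le d$ has, for every monomial order, a Gröbner basis of degree $\le D(n,d)$. Define $D_h(n,d)$ in the same way for homogeneous ideals.

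### Previous results

Dubé [Du] proved $D(n,d)\le 2(d^2/2+d)^{2^{n-1}}$. Mayr and Ritscher [MR] refined this (see also [Li, Theorem 1]). If $I$ is homogeneous of codimension $c$ and $r=\dim S/I\ge1$, then its reduced Gröbner bases have degree at most
$$2\left(\frac{d^c+d}{2}\right)^{2^{r-1}}.\tag{1}$$

Doubly exponential lower bounds go back to Mayr and Meyer [MM]. The best one known to me is Yap's [Ya]: $D(n,d)\ge d^{2^m}$ with $m\sim n/2$, for large $n$ and $d$. So the constant $\beta$ in the growth rate $d^{2^{\beta n}}$ was known only to lie between $1/2$ and $1$.

There are exact results in low dimension. Conca and Sidman [CoS] computed the lexicographic degree, in general coordinates, of smooth complete intersection curves in $\mathbb P^3$. For type $(d,d)$ with $d\geq3$ it is $1+d^2(d-1)^2/2$. Ahn, Kwak and Song [AKS] treated smooth surfaces on a quadric in $\mathbb P^4$.

### New results

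**Theorem A.** Let $c\ge2$, $r\ge1$, $n=c+r$ and $d\ge n^3$, and put $\eta=\max\{2/d,\ n^6/(4d^2)\}$. Let $I=(f_1,\dots,f_c)$, where each $f_i$ is a product of $d$ linear forms and any $n$ of these $cd$ forms are independent. In general coordinates, every lexicographic Gröbner basis of $I$ has an element of degree at least
$$2\left(\frac{(1-\eta)d^c}{2}\right)^{2^{r-1}}.$$

Thus (1) is asymptotically exact, including its constant, for all $c\ge2$ and $r\ge1$. The extremal ideals are radical complete intersections.

**Theorem B.**

1. For $n\ge3$ and $d\ge n^6$, both $D_h(n,d)$ and $D(n-1,d)$ lie between
$$2\left(\frac{d^2}{2}-d\right)^{2^{n-3}}\quad\text{and}\quad 2\left(\frac{d^2}{2}+\frac d2\right)^{2^{n-3}}.$$
The upper bound holds for all $d$.
2. There is an absolute constant $n_0$ such that $D_h(n,d)\ge d^{\,2^{n-6\sqrt n}}$ for all $n\ge n_0$ and all $d\ge2$.

In particular $\beta=1$, even for quadrics.

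Mayr–Meyer type examples have large Gröbner bases because they have large regularity. Our last result shows that regularity cannot reach the above growth rate. Let $F_1=F_2=1$, $F_3=2,\dots$ be the Fibonacci numbers.

**Theorem C.** Let $n\ge4$, and let $I\subset S$ be a proper nonzero homogeneous ideal generated in degrees $\le d$. Then
$$\operatorname{reg}I\le(120d)^{F_{n-1}}.$$
If $\dim S/I\le3$, then $\operatorname{reg}I=O(n^2d^{n-2})$.

The known general bounds are $(2d)^{2^{n-2}}$ (Galligo and Giusti in characteristic zero, [CaS] in general), $d^{2^{n-2}}$ [CD], and $(3d^3)^{2^{n-4}}$ [CFN]. For the related problem of syzygy degrees, Lazard [La] obtained an exponent of order $(\sqrt3)^n$; I quote this from memory and do not use it. The exponent in Theorem C has order $(1.618\ldots)^n$.

For $\dim S/I=2$, Chardin and Fall [CF] gave an upper bound of order $d^{n-1}$ and examples of order $d^{n-2}$. Theorem C closes that gap. It also shows that the worst regularity has order exactly $d^2$ in four variables and $d^3$ in five.

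### Method

The proof of Theorem C draws on an idea of Miyazaki and Vogel [MV]. They separate an ideal by the dimensions of its components, follow the lengths of the embedded components (the *arithmetic degrees* of Bayer and Mumford) under hypersurface sections, and compare these lengths with regularity. Section 5 applies this accounting directly.

For Theorems A and B we use general projections. We show that our lower bound for the arithmetic degree of the initial ideal is essentially squared each time the dimension drops by one.

As in [CoS] and [AKS], the link with Gröbner bases is through Green's partial elimination ideals [Gr2] and double loci. Iterated double loci become very singular and need not be reduced. We avoid analysing them: at each step we remove the hypersurface part and follow only a family of linear components.

## 2. Projecting linear components

Subspaces are defined over $k$, and zero sets are taken over $\bar k$. Write $P_L$ for the ideal of a subspace $L$ of a vector space $V$. Call $L$ a *simple component* of a homogeneous ideal $J\subset k[V]$ if $J$ and $P_L$ agree after localizing at $P_L$.

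For $J\ne0$ write $J=gJ^\flat$, where $g$ is the greatest common divisor of the elements of $J$. The zero set of $J^\flat$ has codimension at least $2$. A simple component of $J$ of codimension at least $2$ does not lie in $\{g=0\}$, so it is also a simple component of $J^\flat$.

Let $0\ne p\in V$, let $\pi:V\to V'=V/kp$ be the projection, and put $R=k[V']$. Then $k[V]=R[x]$ for any linear form $x$ with $x(p)=1$. The first two partial elimination ideals are
$$K_0J=J\cap R,\qquad K_1J=\{a\in R:\ ax+b\in J\text{ for some }b\in R\}.$$
They do not depend on $x$, and they commute with localization of $R$.

**Lemma 1.** Suppose that the zero set $X$ of $J$ has codimension at least $2$, and that $p$ is general.

(a) If $L$ is a simple component of $J$, then $\pi L$ is a simple component of $K_0J$, of the same dimension. Distinct $L$ have distinct images.

(b) If $L,L'$ are simple components of codimension $2$ with $L+L'=V$, then $\pi L\cap\pi L'$ is a simple component of $K_1J$, of codimension $2$ in $V'$. Distinct unordered pairs give distinct components.

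*Proof.* Since $p\notin X$, the ideal $J$ contains a form monic in $x$. So $k[V]/J$ is finite over $R$.

(a) Let $B=\operatorname{Supp}(P_L/J)\subset X$, and choose $a\in L\setminus B$. As $B$ has codimension at least $2$, a general line through $a$ misses $B$. Hence the closed set $\pi B$ does not contain $\pi L$.

It follows that $J$ and $P_L$ agree after localizing $R$ at $P_{\pi L}$. Since $P_L\cap R=P_{\pi L}$, the component $\pi L$ is simple. Every other component of $X$ lies in $B$, so it has a different image.

(b) Let $B=\operatorname{Supp}((P_L\cap P_{L'})/J)\subset X$. It contains neither $L$ nor $L'$. For $(a,a')\in L\times L'$, consider the line of points $(1-t)a+ta'$.

For each $t\ne0,1$, the map $(a,a')\mapsto(1-t)a+ta'$ is a linear surjection onto $V$. So the preimage of $B$ has codimension at least $2$, and the union of these preimages over all such $t$ has codimension at least $1$. The preimages for $t=0,1$ are proper closed subsets. Therefore the line misses $B$ for general $(a,a')$.

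The map $(a,a')\mapsto a'-a$ is also surjective, so a general $p$ is the direction of such a line. Consequently $Z=\pi L\cap\pi L'$ is not contained in $\pi B$. After localizing $R$ at $P_Z$, we may thus replace $J$ by $P_L\cap P_{L'}$.

Write $P_L=(h,x-\ell)$ and $P_{L'}=(h',x-\ell')$, with $h,h',\ell,\ell'\in R_1$. The four generators are independent because $L+L'=V$. Hence $P_Z=(h,h')$ and $\ell-\ell'\notin P_Z$. For $u,v\in R$,
$$ux+v\in P_L\cap P_{L'}\iff u\ell+v\in(h)\ \text{ and }\ u\ell'+v\in(h').$$
Given $u$, such a $v$ exists exactly when $u(\ell-\ell')\in P_Z$, that is, when $u\in P_Z$. So $Z$ is simple.

Any third component of $X$ lies in $B$, so its image does not contain $Z$. Thus $Z$ determines the pair $\{L,L'\}$. ∎

For a finite family $\mathcal L$ of subspaces, let $\mu(\mathcal L)$ be the largest number of members that contain a common nonzero vector. For a one-dimensional kernel, the next lemma is related to Lovász's description of Dilworth truncation [Lo].

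**Lemma 2.** Let $\mathcal L$ be a finite family of $r$-dimensional subspaces of $V$. Let $\pi:V\to W$ be a general surjection, with $\dim W>r$. Then every fibre of $\pi$ contains at most $\dim W$ points of $\bigcup\mathcal L$. Consequently
$$\mu(\pi\mathcal L)\le(\dim W)\,\mu(\mathcal L).$$

*Proof.* Let $p_1,\dots,p_s$ be a basis of $\ker\pi$. Failure of the assertion is a constructible condition on the $p_j$. So we may take their coordinates to be independent indeterminates, generating a field $K$ over $k$.

Suppose that
$$q+\sum_j\lambda_{ij}p_j\in L_i\qquad(i=1,\dots,m),$$
where $L_i\in\mathcal L$ and the vectors $\lambda_i=(\lambda_{ij})_j$ are distinct. The membership conditions are linear in $(q,\lambda)$, and $K$ is infinite. So we may take $q$ and $\lambda$ to be defined over $K$.

Choose a nonzero linear form $h_i$ over $K$ that vanishes on $L_i$ and on all the $p_j$. A $k$-derivation $\partial$ of $K$, applied coordinatewise, preserves $L_i\otimes K$. Applying $\partial$ and then $h_i$ gives
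$$h_i(\partial q)+\sum_j\lambda_{ij}h_i(\partial p_j)=0.$$
The vectors $\partial p_j$ can be prescribed arbitrarily. Therefore $\sum_i\alpha_ih_i=0$ implies $\sum_i\alpha_i\lambda_{ij}h_i=0$ for every $j$.

So the space of linear relations among the $h_i$ is stable under the matrices $\operatorname{diag}(\lambda_{1j},\dots,\lambda_{mj})$. Since the $\lambda_i$ are distinct, these matrices generate the algebra of all diagonal matrices. A nonzero relation would then force some $h_i=0$. Hence the $h_i$ are independent forms on $W$, and $m\le\dim W$. ∎

## 3. Repeated squaring

Use the lexicographic order with $x_1>\dots>x_n$. Let $S_m$ be the ring of the last $m$ variables. Fix $j\ge1$ and put $z=x_{n-j}$, the first variable of $S_{j+1}$.

Say that an ideal $J\subset S_m$, with $m\ge j+1$, has property $\mathsf P_j(E)$ if there is a monomial $u$ in the variables of $S_m$ preceding $z$ such that:

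- $uv\in\operatorname{in}(J)$ for some monomial $v\in S_{j+1}$;
- every such $v$ has degree at least $E$ in $z$.

This property forces every Gröbner basis of $J$ to have degree at least $E$. Indeed, some leading monomial $u'v'$ of the basis divides $uv$, with $u'\mid u$ and $v'\in S_{j+1}$. Then $uv'\in\operatorname{in}(J)$, so $\deg v'\ge E$.

**Lemma 3.** If $J^\flat$ has $\mathsf P_j(E)$, then so does $J$. The same holds with $K_0J$ or $K_1J$ in place of $J^\flat$, when $m\ge j+2$ and the first variable $x$ of $S_m$ is eliminated.

*Proof.* Let $u$ be a witness for the given ideal. In the first case, $\operatorname{in}(J)=\operatorname{in}(g)\operatorname{in}(J^\flat)$. Write $\operatorname{in}(g)=u_0v_0$, with $u_0$ in the variables preceding $z$ and $v_0\in S_{j+1}$. Then $uu_0v\in\operatorname{in}(J)$ exactly when $v=v_0v'$ with $uv'\in\operatorname{in}(J^\flat)$. So $uu_0$ is a witness for $J$.

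For a monomial $w\in S_{m-1}$ and $i=0,1$, we have $x^iw\in\operatorname{in}(J)$ exactly when $w\in\operatorname{in}(K_iJ)$. So in the other cases $x^iu$ is a witness. ∎

Let $\mathcal L$ be a family of $M$ subspaces of dimension $r$. Call an ordered pair $(L,L')$ *close* if $\dim(L+L')\le r+1$; this includes the pairs with $L=L'$. Put
$$\sigma(\mathcal L)=\frac{\#\{\text{close pairs}\}}{M^2},\qquad \varepsilon(\mathcal L)=\frac{\mu(\mathcal L)}{M}.$$

**Proposition 4.** Let $I\subset S$ be homogeneous, with a family $\mathcal L$ of $M$ simple components of dimension $r$, where $1\le r\le n-2$. Let $0\le\eta\le1/4$. If $r\ge2$, assume that
$$\sigma(\mathcal L)\le\eta,\qquad n^4\varepsilon(\mathcal L)\le\eta.$$
Then, in general coordinates, $I$ has $\mathsf P_j(E_j)$ for $1\le j\le r$, where
$$E_j=2\left(\frac{(1-\eta)M}{2}\right)^{2^{r-j}}.$$

Nothing is assumed about the other components of $I$.

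*Proof.* We choose the basis $p_1,\dots,p_n$ dual to the coordinates one vector at a time, each general given its predecessors. Such bases are Zariski dense. The initial ideal is constant on a nonempty open set of bases [Ei, §15.9], so it suffices to treat these bases. We project along $p_1,p_2,\dots$ in turn.

For $j=r,\dots,1$ we construct an ideal $J_j\subset S_{j+2}$, obtained from $I$ by the operations of Lemma 3. It comes with a family $\mathcal L_j$ of $M_j$ simple components of dimension $j$. For $j\ge2$ the family will satisfy
$$\sigma(\mathcal L_j)\le\eta,\qquad n^3\varepsilon(\mathcal L_j)\le\eta.\tag{2}$$

*Start.* Apply the operation $J\mapsto K_0(J^\flat)$ to $I$ a total of $n-r-2$ times. By Lemma 1(a), this gives $J_r$ and $\mathcal L_r$ with $M_r=M$. A general projection to dimension $r+2$ creates no new close pairs. Together with Lemma 2, this gives (2).

*Step.* Let $j\ge2$, and write $\sigma,\varepsilon$ for the invariants of $\mathcal L_j$. Let $\pi$ be the next projection, and put $J_{j-1}=K_1(J_j^\flat)$. Let $\mathcal L_{j-1}$ consist of the spaces $\pi L\cap\pi L'$ with $(L,L')$ not close. By Lemma 1(b), these are simple components, and
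$$M_{j-1}=(1-\sigma)M_j^2/2.\tag{3}$$

By Lemma 2, a nonzero vector lies on at most $n\varepsilon M_j$ of the hyperplanes $\pi L$. It therefore lies on at most $(n\varepsilon M_j)^2/2$ new members. Hence
$$n^3\varepsilon(\mathcal L_{j-1})\le\frac{n^5\varepsilon^2}{1-\sigma}\le\frac{4\eta^2}{3n}\le\eta.$$

Now suppose $j\ge3$, so that the new ambient space has dimension at least $4$. Two new members are close exactly when the equations of their four hyperplanes are dependent. Any three or fewer linear forms have a common nonzero zero. So their span contains the equations of at most $n\varepsilon M_j$ of the hyperplanes.

It follows that there are at most $3n\varepsilon M_j^4$ dependent ordered quadruples. Each ordered pair of new members comes from four quadruples, so
$$\sigma(\mathcal L_{j-1})\le\frac{3n\varepsilon M_j^4}{4M_{j-1}^2}=\frac{3n\varepsilon}{(1-\sigma)^2}\le\frac{16\eta}{3n^2}\le\eta.$$
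This completes the construction.

*Conclusion.* By (2) and (3), $M_{j-1}/2\ge(1-\eta)(M_j/2)^2$. Hence
$$M_j/2\ge(1-\eta)^{2^{r-j}-1}(M/2)^{2^{r-j}}\ge E_j/2.$$
By Lemma 1(a), the ideal $K_0(J_j^\flat)\subset S_{j+1}$ has $M_j$ distinct hyperplanes as simple components. So it is nonzero, and each of its elements is divisible by the product of their equations. Each equation involves $z=x_{n-j}$, because $p_{n-j}$ is general. Thus this ideal has $\mathsf P_j(M_j)$, with $u=1$. By Lemma 3, so does $I$. ∎

**Remark (arithmetic degrees).** Let $G$ be the lexicographic generic initial ideal of $I$, and let $P=(x_1,\dots,x_{n-j})$. Since $G$ is Borel-fixed, $G:z^\infty=G:P^\infty$ [Ei, §15.9]. So the monomials $uz^a$ with $0\le a<E_j$ are $P$-torsion in $(S/G)_P$, and they are independent over $k(x_{n-j+1},\dots,x_n)$. Thus the arithmetic degree of $G$ in Krull dimension $j$ is at least $E_j$.

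## 4. Proofs of Theorems A and B

**Proof of Theorem A.** Choosing one factor from each $f_i$ gives $M=d^c$ simple components of dimension $r$. If $r\ge2$, two of them are close exactly when the choices differ in at most one position. Hence
$$\sigma=\frac{1+c(d-1)}{d^c}\le\frac2d.$$
At most $n-1$ of the linear forms vanish at any nonzero vector. The inequality of arithmetic and geometric means gives $\mu\le(n/c)^c$. Therefore
$$n^4\varepsilon\le n^4\left(\frac{n}{cd}\right)^c\le\frac{n^6}{4d^2}.$$
Since $d\ge n^3$, we have $\eta\le1/4$. Apply Proposition 4 with $j=1$. ∎

**Proof of Theorem B(1).** Put $U(d)=2((d^2+d)/2)^{2^{n-3}}$. Since
$$\frac{d^{c+1}+d}{2}\le\left(\frac{d^c+d}{2}\right)^2,$$
the bound (1) is at most $U(d)$ for $2\le c\le n-1$. For $c=n$, the ideal contains all forms of degree $n(d-1)+1$, and $n(d-1)+1\le d^{n-1}+d\le U(d)$. For $c=1$, write $I=gI^\flat$ with $e=\deg g$. Multiplying a Gröbner basis of $I^\flat$ by $g$ gives the bound $e+U(d-e)\le U(d)$.

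So $D_h(n,d)\le U(d)$. Homogenizing the generators gives the standard inequality $D(n-1,d)\le D_h(n,d)$ [Du; Li, §2].

For the lower bound on $D_h(n,d)$, take $c=2$ in Theorem A. Here $\eta=2/d$, because $d\ge n^6$.

For $D(n-1,d)$, set $x_n=1$ in this example. The lexicographic initial ideal of the resulting ideal is obtained from $\operatorname{in}(I)$ by setting $x_n=1$. By $\mathsf P_1(E_1)$, it contains some monomial $ux_{n-1}^a$, and every such monomial has $a\ge E_1$. So every lexicographic Gröbner basis again has degree at least $E_1$. ∎

**Proof of Theorem B(2).** If $d\ge n^3$, Theorem A gives
$$D_h(n,d)\ge2(3d^2/8)^{2^{n-3}}\ge d^{2^{n-3}}.$$
For smaller $d$ we use quadrics.

Let $s=\lfloor\sqrt n\rfloor-2$. Let $\mathcal E$ be a general $s^2$-dimensional space of $2s\times2s$ matrices. The matrices of rank at most $s$ form a cone of codimension $s^2$, so every nonzero $X\in\mathcal E$ has rank greater than $s$. By generality, no nonzero vector with entries in $\{0,\pm1\}$ is killed by all of $\mathcal E$.

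On the space of tuples $(t_0,t,y,X)\in k\times k^{2s}\times k^{2s}\times\mathcal E$, consider the ideal generated by the quadrics
$$t_i(t_i-t_0),\qquad (t_0y-Xt)_i\qquad(1\le i\le2s).$$
It uses $s^2+4s+1\le n$ variables. For each $\tau\in\{0,1\}^{2s}$, the subspace
$$L_\tau=\{t=t_0\tau,\ y=X\tau\}$$
is a simple component, as one sees by inverting $t_0$. This gives $M=4^s$ components of dimension $r=s^2+1$.

For $\tau\ne\tau'$, the intersection $L_\tau\cap L_{\tau'}$ is cut out in $L_\tau$ by $t_0=0$ and $X(\tau-\tau')=0$. It has codimension at least $2$ in $L_\tau$, so $\sigma=4^{-s}$.

A vector with $t_0\ne0$ lies on at most one $L_\tau$. A nonzero vector of some $L_\tau$ with $t_0=0$ has $X\ne0$. The equation $X\tau=y$ then confines $\tau$ to an affine space of dimension less than $s$. Such a space projects injectively to fewer than $s$ coordinates, so it contains at most $2^s$ points of $\{0,1\}^{2s}$. Hence $\varepsilon\le2^{-s}$.

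For large $n$, Proposition 4 applies with $\eta=1/4$ and gives
$$D_h(n,2)\ge 2(3\cdot4^s/8)^{2^{s^2}}\ge(2^s)^{2^{s^2}}.$$
Finally, $s^2\ge n-6\sqrt n$, and $2^s\ge n^3>d$ for large $n$. ∎

## 5. Proof of Theorem C

We may assume that $k$ is algebraically closed. Let $\mathfrak m=(x_1,\dots,x_n)$, and write $\ell$ for length. We use three known facts, in which $y$ is a general linear form.

- **(R1)** For a finitely generated graded module $M$, $\operatorname{reg}M$ is the maximum of $\operatorname{reg}(M/yM)$ and the top degree of $H^0_{\mathfrak m}(M)$ [Ei, Proposition 20.20].
- **(R2)** A proper nonzero homogeneous ideal generated in degrees $\le d$ in $m$ variables has regularity at most $m(d-1)+1$, provided that $m\le3$ or that its quotient has dimension at most $1$ [CFN, Example 3.6; CF, Corollary 1.3].
- **(R3)** Green's restriction theorem [Gr1]: $\dim(S/(J,y))_i\le\dim(S/(J^{\rm lex},x_n))_i$, where $J^{\rm lex}$ is the lex-segment ideal with the Hilbert function of $J$.

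We need the following consequence of (R3).

**Lemma 5.** Let $T$ be a graded $S$-module of finite length, generated in degrees $\le a$. For general $y$,
$$\sum_{i>a}(i-a)\dim(T/yT)_i\le n\,\ell(T).$$
In particular, $T/yT$ vanishes in degrees above $a+\sqrt{2n\ell(T)}$.

*Proof.* Filter $T$ by cyclic modules and use (R3). It then suffices to show that $i|\mathcal A_0|\le n|\mathcal A|$, where $\mathcal A$ is the set of degree $i$ monomials outside a lex-segment ideal, and $\mathcal A_0$ consists of those not involving $x_n$.

If $w$ has degree $e$ and divides a member of $\mathcal A_0$, then $wx_n^{i-e}\in\mathcal A$. Let $N_e$ be the number of monomials of degree $e$ in $n-1$ variables. Deleting a random factor, counted with multiplicity, from a uniformly random monomial gives a uniformly random monomial of one degree less. So there are at least $|\mathcal A_0|N_e/N_i$ such $w$. Summing over $e\le i$ gives
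$$|\mathcal A|\ge|\mathcal A_0|\,\frac{i+n-1}{n-1}.$$

For the last claim, note that if $(T/yT)_{a+e}\ne0$, then $T/yT$ is nonzero in all the degrees $a+1,\dots,a+e$. ∎

Choose general linear forms $y_n,\dots,y_1$. Put $R_n=S/I$ and $R_{j-1}=R_j/y_jR_j$. Define
$$T_j=(0:_{R_j}y_j),\qquad\lambda_j=\ell(H^0_{\mathfrak m}(R_j)),\qquad r_j=\max\{d,\operatorname{reg}R_j+1\}.$$
Thus $\lambda_j$ is the arithmetic degree of $R_j$ at the irrelevant ideal, and $\lambda_0=1$.

Let $H=H^0_{\mathfrak m}(R_j)$. The module $H/y_jH$ has length $\ell(T_j)$ and embeds in $H^0_{\mathfrak m}(R_{j-1})$. Also $y_j^{r_j}H=0$. Therefore, as in [CaS],
$$\ell(T_j)\le\lambda_{j-1},\qquad\lambda_j\le r_j\lambda_{j-1}.\tag{4}$$

Let $I_j$ be the ideal defining $R_j$ in $j$ variables. Then $T_j(-1)=\ker(I_j/y_jI_j\to I_{j-1})$. This is a quotient of the module of syzygies on generators of $I_{j-1}$ of degree at most $d$. Hence
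$$T_j\text{ is generated in degrees}\le r_{j-1}.\tag{5}$$

**Proposition 6.** For $n\ge4$,
$$r_n\le9r_{n-1}+5n\,r_{n-2}\lambda_{n-3}.$$

*Proof.* Write $y,y',y''$ for $y_n,y_{n-1},y_{n-2}$, and put $A=k[y,y',y'']$. Let $G\to R_n$ be a minimal graded free cover over $A$, possibly of infinite rank, with kernel $N$. We will bound $\operatorname{reg}_AN$.

*Step 1: generators and rank of $N$.* The generators of $N$ are counted by the Koszul homology $H_1(y,y',y'';R_n)$. By the Koszul long exact sequences, this module is filtered by quotients of
$$(T_n/y'T_n)(-1),\qquad T_{n-1}(-1),\qquad T_{n-2}(-1).$$
The last two vanish in degrees above $r_{n-1}$. By (4), (5) and Lemma 5, $N$ is therefore finitely generated, in degrees at most
$$r_{n-1}+1+\sqrt{2nr_{n-1}\lambda_{n-2}}\ \le\ b:=3r_{n-1}+\tfrac n2\lambda_{n-2}.$$

The rank of $N$ is $\rho=\sum_{i\ge1}(-1)^{i-1}\ell(H_i(y,y',y'';R_n))$. In the long exact sequence for $y''$, the finite-length modules $H_i(y,y';R_n)$ with $i\ge1$ cancel in pairs. So
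$$\rho=\ell(T_{n-2})\le\lambda_{n-3}.$$

Also $H^0_{\mathfrak m}(R_n)\subset H^0_{A_+}(R_n)\cong H^1_{A_+}(N)$. By (R1), we are done if $N=0$, and otherwise
$$r_n\le\max\{r_{n-1},\operatorname{reg}_AN\}.\tag{6}$$

*Step 2: local numbers of generators.* Let $\bar N$ be the kernel of $G/yG\to R_{n-1}$. It is the quotient of $N/yN$ by the finite-length module $T_n(-1)$. Its number of minimal generators in degree $i$ is $\nu_i=\dim H_1(y',y'';R_{n-1})_i$.

Put $a=r_{n-2}+1$ and $\nu_{>j}=\sum_{i>j}\nu_i$. For $i>a$, the Koszul sequence gives $\nu_i=\dim(T_{n-1}/y''T_{n-1})_{i-1}$. By (4), (5) and Lemma 5,
$$\sum_{j\ge a}\nu_{>j}=\sum_{i>a}(i-a)\nu_i\le n\lambda_{n-2}.$$
For $1\le i<\rho$, let $e_i$ be the least $j\ge a$ with $\nu_{>j}<i$. Then
$$e:=\sum_ie_i\le\rho a+n\lambda_{n-2}.\tag{7}$$

Let $Q_j$ be the quotient of $N$ by the submodule generated in degrees $\le j$. Along the line $y=0$ in $\mathbb P^2=\operatorname{Proj}A$, the sheaf of $Q_j$ needs at most $\nu_{>j}$ local generators, by Nakayama's lemma. The locus where it needs more is closed and misses a line, so it is finite.

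*Step 3: a Bourbaki sequence with controlled degrees.* For $i=\rho-1,\dots,1$, we choose $f_i\in N_{e_i}$ so that the quotient of $N$ by the chosen elements remains torsion-free, with the rank dropping by one each time.

Before $f_i$ is chosen, this quotient $N'$ has rank $i+1$. Outside finitely many points, its sheaf is locally free and the sheaf of $Q_{e_i}$ needs at most $i-1$ generators. At each remaining point, $N_{e_i}$ spans a subspace of dimension at least $2$ in the fibre of $N'$. A dimension count now shows that a general $f_i\in N_{e_i}$ vanishes at only finitely many points.

Hence $N'/Af_i$ is free at the homogeneous primes of height one. At primes of greater height it has positive depth, by the depth lemma. So it is torsion-free, as required.

We obtain a submodule $F=\bigoplus_iA(-e_i)$ of $N$ with $N/F$ torsion-free of rank one. Choose $\rho$ coordinates of $G$ onto which $N$ projects injectively. In these coordinates, the map
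$$v\mapsto\det(f_1,\dots,f_{\rho-1},v)$$
identifies $N/F$ with a shifted ideal $\mathfrak a(e')$. Here $e'\le e$, because $G$ is generated in nonnegative degrees.

The ideal $\mathfrak a$ is generated in degrees at most $b+e'$, so $\operatorname{reg}\mathfrak a\le3(b+e')$ by (R2). (This is trivial if $\mathfrak a=A$.) It follows that $\operatorname{reg}_AN\le3b+2e$. By (4) and (7),
$$3b+2e\le9r_{n-1}+\left(\tfrac72n+4\right)r_{n-2}\lambda_{n-3}.$$
Together with (6), this proves the proposition. ∎

**Proof of Theorem C.** Put $\phi_1=1$ and $\phi_j=F_{j-1}$ for $j\ge2$. For $j\ge4$ we have $\phi_j=\phi_1+\dots+\phi_{j-2}$ and $\phi_j>\phi_{j-1}$. Let $C=120d$. We claim that $r_j\le C^{\phi_j}/40$ for $1\le j\le n$.

For $j\le3$ this follows from (R2). For $j\ge4$, apply Proposition 6 to $R_j$, and use $\lambda_{j-3}\le r_1\cdots r_{j-3}$ from (4). By induction,
$$r_j\le\frac{C^{\phi_j}}{40}\left(\frac9C+\frac{5j}{40^{\,j-3}}\right)\le\frac{C^{\phi_j}}{40}.$$
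This proves the first assertion.

Suppose now that $\dim S/I\le3$. Then $r_j\le nd$ for $j\le n-2$, by (R2). For $j\le n-3$, the ring $R_j$ is a quotient of an Artinian complete intersection of forms of degree $d$, so $\lambda_j\le d^j$. Applying Proposition 6 twice (once if $n=4$) gives
$$r_n\le81nd+45n^2d^{n-3}+5n^2d^{n-2}.\qquad∎$$

## 6. What remains open

For fixed $d$, Theorem B determines $\log_2\log_dD(n,d)$ up to $O(\sqrt n)$. I do not know whether this error term can be made bounded. Our lower bounds use an infinite field and the lexicographic order. The exact growth rate of regularity is not determined here.

## References

- [AKS] J. Ahn, S. Kwak, Y. Song, *The degree complexity of smooth surfaces of codimension 2*, arXiv:1008.0978.
- [CaS] G. Caviglia, E. Sbarra, *Characteristic-free bounds for the Castelnuovo–Mumford regularity*, Compositio Math. 141 (2005).
- [CD] G. Caviglia, A. De Stefani, *Linearly presented modules and bounds on the Castelnuovo–Mumford regularity of ideals*, arXiv:2104.13129.
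- [CF] M. Chardin, A. L. Fall, *Sur la régularité de Castelnuovo–Mumford des idéaux, en dimension 2*, arXiv:math/0503740.
- [CFN] M. Chardin, A. L. Fall, U. Nagel, *Bounds for the Castelnuovo–Mumford regularity of modules*, arXiv:math/0609018.
- [CoS] A. Conca, J. Sidman, *Generic initial ideals of points and curves*, arXiv:math/0402418.
- [Du] T. W. Dubé, *The structure of polynomial ideals and Gröbner bases*, SIAM J. Comput. 19 (1990).
- [Ei] D. Eisenbud, *Commutative Algebra with a View Toward Algebraic Geometry*, Springer, 1995.
- [Gr1] M. Green, *Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann*, Lecture Notes in Math. 1389 (1989).
- [Gr2] M. Green, *Generic initial ideals*, in Six Lectures on Commutative Algebra, Birkhäuser, 1998.
- [La] D. Lazard, *A note on upper bounds for ideal-theoretic problems*, J. Symbolic Comput. 13 (1992).
- [Li] Y. Liang, *Degree bounds for Gröbner bases of modules*, arXiv:1905.07517.
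- [Lo] L. Lovász, *Flats in matroids and geometric graphs*, in Combinatorial Surveys, Academic Press, 1977.
- [MM] E. W. Mayr, A. R. Meyer, *The complexity of the word problems for commutative semigroups and polynomial ideals*, Adv. Math. 46 (1982).
- [MR] E. W. Mayr, S. Ritscher, *Dimension-dependent bounds for Gröbner bases of polynomial ideals*, J. Symbolic Comput. 49 (2013).
- [MV] C. Miyazaki, W. Vogel, *Towards a theory of arithmetic degrees*, Manuscripta Math. 89 (1996).
- [Ya] C. K. Yap, *A new lower bound construction for commutative Thue systems with applications*, J. Symbolic Comput. 12 (1991).
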